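\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{problem}{Problem}

\begin{document}

\title[Manifolds with Given Curvature Distribution]
{L\'evy-Gromov and Faber-Krahn Type Inequalities for Manifolds with
Given Curvature Distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A tree with given degree sequence has least first Dirichlet eigenvalue
when its degrees increase outwards from a center. We find counterparts
of this theorem on manifolds. The main result is a L\'evy-Gromov
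inequality, sharp in every dimension and for every volume, in which
the minimum of the (non-negative) Ricci curvature is replaced by its
whole distribution. The Cheeger constant is least for the sphere of
revolution whose curvature decreases from both poles to the equator.
This sphere also has the least spectral gap in dimension two, while the
corresponding statement fails in every higher dimension. In all
dimensions we determine the Faber-Krahn bound up to an absolute factor,
and exactly in the limit of small volume.
\end{abstract}

\maketitle

\section{Introduction}

Friedman \cite{Fri} asked for a Faber-Krahn theorem on regular trees,
and such theorems were proved by Leydold \cite{Ley} and Pruss
\cite{Pru}. B{\i}y{\i}ko\u{g}lu and Leydold \cite{BL} removed the
regularity assumption. They prescribed the degrees of a tree but not
their positions, and showed that the first Dirichlet eigenvalue is
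least for an approximate ball in which the degrees increase with the
distance from the center. They pointed out that no corresponding
result for the Laplace-Beltrami operator was known. Later work has
treated further classes of graphs, see e.g.\ \cite{LLY}.

At a vertex of degree $d$ the number $2-d$ plays the role of curvature.
On a manifold we should therefore prescribe how much volume carries
each value of the curvature, and leave open where this volume lies.
The classical comparison theorems use only an extreme value. This is so
for the isoperimetric inequality of L\'evy and Gromov \cite{Gro}, for
the Faber-Krahn inequality of B\'erard and Meyer \cite{BM}, and for the
eigenvalue bound of Lichnerowicz. Sharp refinements are known when the
diameter is prescribed as well \cite{Mil}. For variable curvature there
are estimates in terms of integral norms \cite{Gal,Aub,LR}, and
Veysseire \cite{Vey} bounded the spectral gap by the harmonic mean of
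the Ricci curvature. These results do not identify the best bound for a
given distribution. The closest earlier work is two-dimensional.
Following Benjamini and Cao \cite{BC}, Topping \cite{Top} and Morgan,
Hutchings and Howards \cite{MHH} proved isoperimetric inequalities
that involve the distribution of the Gauss curvature. They depend on
the Gauss-Bonnet formula.

Here we solve the isoperimetric problem for every distribution of
non-negative Ricci curvature, in every dimension, and we decide in
which dimensions the same extremal manifold governs the spectral gap.
The new tool is a rearrangement version of the Heintze-Karcher
inequality.

\section{Curvature sequences and sorted spheres}

Throughout, $M$ is a smooth closed connected Riemannian manifold of
dimension $n\ge2$. We write $|E|$ and $|\partial E|$ for volume and
boundary area, $m(E)=|E|/|M|$ for relative volume, and $\rho(x)$ for
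the least eigenvalue of the Ricci tensor at $x$. The
\emph{isoperimetric profile} and the \emph{Cheeger constant} are
\[
 I_M(v)=\inf_{m(E)=v}\frac{|\partial E|}{|M|},\qquad
 h(M)=\inf_{0<v\le1/2}\frac{I_M(v)}{v}.
\]
The first Dirichlet eigenvalue of a domain is $\lambda(\Omega)$, and the
first positive eigenvalue of $M$ is $\lambda_1(M)$. The first positive
zero of the Bessel function of order $\nu$ is $j_\nu$. A
\emph{rearrangement} of a function is any function with the same
distribution.

\begin{definition}
A \emph{curvature sequence} is a bounded non-increasing function
$k\colon[0,1]\to[0,\infty)$ with $\int k>0$. The class $\cM_k$ consists
of all $n$-dimensional $M$ such that $\rho\ge\kappa$ almost everywhere
for some rearrangement $\kappa$ of $k$ on $(M,m)$.
\end{definition}

Equivalently, $m\{\rho\le s\}\le|\{k\le s\}|$ for all real $s$. If
$\Ric\ge0$ on $M$ and $\Ric>0$ at one point, then $M\in\cM_k$ for the
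decreasing rearrangement $k$ of $\rho$. Nothing is assumed about
topology, volume, diameter or sectional curvature.

\begin{problem}
Find the best isoperimetric and eigenvalue bounds that hold in $\cM_k$,
and the manifolds that attain them.
\end{problem}

The candidates are rotationally symmetric. For a bounded measurable
$r\ge0$ on $[0,1]$ with $\int r>0$, let $I_r$ be the solution of
\begin{equation}\label{eq:ode}
 -II''-\frac{I'^2}{n-1}=r,\qquad I>0\text{ on }(0,1),\qquad I(0)=I(1)=0,
\end{equation}
see Lemma~\ref{lem:ode}. For constant $r$ this equation is familiar
from \cite{BP,Bay}. With $I=I_r$ and $J=I^{n/(n-1)}$ consider on
$(0,1)\times S^{n-1}$ the metric
\begin{equation}\label{eq:metric}
 dt^2+f^2g_{S^{n-1}},\qquad dt=dv/I,\qquad f=\varepsilon J^{1/n}.
\end{equation}
The parallel with coordinate $v$ encloses relative volume $v$ and has
relative area $I(v)$. We have $f_t=\varepsilon J'/n$, and the
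eigenvalues of the Ricci tensor are
\begin{equation}\label{eq:ricci}
 -(n-1)\frac{f_{tt}}f=r\qquad\text{and}\qquad
 \frac r{n-1}+(n-2)\frac{1-f_t^2}{f^2}.
\end{equation}

\begin{definition}[Sorted sphere]
Let $k^\sharp(v)=k(2\min\{v,1-v\})$ and $I_*=I_{k^\sharp}$. The
\emph{sorted sphere} $M_k^*$ is the completion of \eqref{eq:metric} for
$r=k^\sharp$ and $\varepsilon=n/J'(0)$.
\end{definition}

For this $\varepsilon$ the poles are not cone points. Between the first
pole and the equator
$(n-1)(1-f_t^2)=\int_0^t2k^\sharp ff_t\,dt\ge k^\sharp f^2$. So the least
Ricci eigenvalue of $M_k^*$ is exactly $k^\sharp$, and $M_k^*\in\cM_k$
whenever it is smooth. This is the case, for instance, if $k$ is smooth
and constant near $0$ and $1$.

\begin{thm}\label{thm:cheeger}
For every $n\ge2$ and every curvature sequence $k$,
\[
 \inf_{M\in\cM_k}h(M)=2I_*(1/2).
\]
If $k>0$ on $(0,1)$, then $M\in\cM_k$ attains the infimum if and only
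if it is isometric to $M_k^*$.
\end{thm}

For other volumes the curvature is still sorted on each side of the
separating hypersurface, but the two sides need not receive equal
shares. We call a function on $[0,1]$ \emph{$v$-sorted} if it is
non-increasing on $[0,v)$ and non-decreasing on $(v,1]$, and put
\[
 \cI_k(v)=\inf\{I_r(v)\colon r\text{ is a $v$-sorted rearrangement of }k\}.
\]

\begin{thm}\label{thm:LG}
For every $n\ge2$, every curvature sequence $k$ and every $0<v<1$,
\[
 \inf_{M\in\cM_k}I_M(v)=\cI_k(v).
\]
\end{thm}

For constant $k$ this is the L\'evy-Gromov inequality. Now let $F_k(v)$
be the infimum of $\lambda(\Omega)$ over all domains
$\Omega\subset M\in\cM_k$ with $m(\Omega)=v$. Put
$k_\uparrow(v)=k(1-v)$ and
$\gamma_k=\lim_{v\to0}I_{k_\uparrow}(v)/v^{1-1/n}$.

\begin{thm}\label{thm:FK}
For $0<v\le1/2$,
\[
 \frac14\Big(\frac{\cI_k(v)}v\Big)^2\le F_k(v)\le
 7\Big(\frac{\cI_k(v)}v\Big)^2 .
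\]
Moreover, $\lim_{v\to0}v^{2/n}F_k(v)=(j_{n/2-1}\gamma_k/n)^2$.
\end{thm}

For the spectral gap the answer depends on the dimension.

\begin{thm}\label{thm:gap}
\begin{enumerate}[(i)]
\item If $n=2$, then $\lambda_1(M)\ge\lambda_1(M_k^*)$ for every
curvature sequence $k$ and every $M\in\cM_k$. Equality holds if and
only if $M$ is isometric to $M_k^*$.
\item For every $n\ge3$ there are $k$ and $M\in\cM_k$ with
$\lambda_1(M)<\lambda_1(M_k^*)$.
\end{enumerate}
\end{thm}

One step towards (i) is the literal translation of the tree theorem of
\cite{BL}. It allows curvature of both signs. Let $D$ be a smooth
compact Riemannian disc, let $K^*\colon[0,|D|]\to\mathbb R$ be the
decreasing rearrangement of its Gauss curvature $K$, and put
\[
 J_D(x)=4\pi x-2\int_0^x(x-y)K^*(y)\,dy .
\]
If $J_D>0$ on $(0,a]$, the metric $dx^2/J_D+J_D\,d\phi^2/4\pi^2$,
$x\le a$, defines a rotationally symmetric disc $D^*(a)$ of area $a$ and
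curvature $K^*(x)$. We call $D^*=D^*(|D|)$ the \emph{sorted disc}. It
exists, for example, whenever $\int_DK_+\le2\pi$.

\begin{thm}\label{thm:disc}
If $D^*$ exists, then $\lambda(D)\ge\lambda(D^*)$, with equality if and
only if $D$ is isometric to $D^*$.
\end{thm}

Unlike the preceding theorems, this one follows quickly from known
tools, namely Topping's inequality and Talenti's argument \cite{Tal}.
For comparison with constant curvature see \cite{Ban,CF}.

We close this section by constructing the models.

\begin{lemma}\label{lem:ode}
Problem \eqref{eq:ode} has a unique solution, and $J_r=I_r^{n/(n-1)}$ is
concave and belongs to $C^1[0,1]$. If uniformly bounded $r_i\ge0$
converge to $r$ in $L^1$, then $J_{r_i}\to J_r$ in $C^1[0,1]$.
\end{lemma}

\begin{proof}
With $\alpha=1-2/n$, equation \eqref{eq:ode} is the case $\eta=0$ of
$-J''=\frac n{n-1}r(J+\eta)^{-\alpha}$. For $0<\eta\le1$ Schauder's
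theorem gives a non-negative solution with zero boundary values. For
$0\le\eta\le1$ any solution is concave, so $Nd\le J\le N$, where
$N=\max J$ and $d(v)=\min\{v,1-v\}$. The Green representation yields
\[
 \tfrac12(N+1)^{-\alpha}\int rd\le N\le2N^{-\alpha}\int rd^{-\alpha}.
\]
Hence $N$ is bounded away from $0$ and $\infty$, and $|J''|$ is at most
a constant times the integrable function $d^{-\alpha}$. The solutions
thus form a precompact set in $C^1[0,1]$, and $\eta\to0$ gives
existence. The difference of two solutions is convex wherever it is
positive, which gives uniqueness. The bounds are uniform along the
$r_i$, so compactness and uniqueness prove the last statement.
\end{proof}

The next lemma uses thin manifolds of revolution, a device that also
serves to prove sharpness in \cite{Mil}.

\begin{lemma}\label{lem:real}
Let $r$ be a piecewise monotone rearrangement of $k$. There are smooth
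rotationally symmetric spheres in $\cM_k$ for which the relative area
of the parallels, as a function of the enclosed relative volume,
converges uniformly to $I_r$.
\end{lemma}

\begin{proof}
Fix $R>\sup k$ and a small $\delta>0$. Compress $r$ affinely onto
$[\delta,1-\delta]$ and extend it by the value $R$. Choose a smooth
majorant $\hat r\le R$ of this function at $L^1$-distance less than
$\delta$ from it. By \eqref{eq:ricci}, the metric \eqref{eq:metric} for
$\hat r$ has $\rho=\hat r$ if $\varepsilon$ is small. Therefore
$m\{\rho\le s\}\le(1-2\delta)|\{k\le s\}|$ for $s<R$.

At small distance $t$ from either pole, $f=c\sin\omega t$ with
$\omega^2=R/(n-1)$ and $c\omega<1$. Such a convex conical tip can be
rounded off within an arbitrarily small neighborhood, keeping the
symmetry and sectional curvature at least $\omega^2$. This leaves the
sets $\{\rho\le s\}$, $s<R$, unchanged and alters the total volume as
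little as we like. So the resulting sphere lies in $\cM_k$. Let
$\delta\to0$ and apply Lemma~\ref{lem:ode}.
\end{proof}

\section{Proof of the Theorems}

We use the following known results.

\begin{proposition}[{\cite[Appendix~C]{Gro}, \cite{Mor}, \cite{HK}}]
\label{prop:gmt}
The value $I_M(v)$ is attained by an open set $E$, called an
isoperimetric region. Outside a closed set of zero area, $\partial E$
is a smooth hypersurface $\Sigma$ of constant mean curvature $s$ (the
sum of the principal curvatures, positive for small balls). Every point
of $\partial E$ that is nearest to some point of $M\setminus\partial E$
lies in $\Sigma$.

For $x\in\Sigma$ let $\gamma_x$ be the inward normal geodesic, $c(x)$
its cut distance, and $y_x(t)$ the Jacobian of the normal exponential
map. Then $y_x(0)=1$, $y_x'(0)=-s$,
\[
 \int_E\psi=\int_\Sigma\int_0^{c(x)}\psi(\gamma_x(t))\,y_x(t)\,dt\,dx
\]
for bounded measurable $\psi$, and
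\[
 -(\log y_x)''-\frac{((\log y_x)')^2}{n-1}
 =\Ric(\gamma_x',\gamma_x')+|S_0|^2,
\]
where $S_0$ is the trace-free second fundamental form of the parallel
hypersurface.
\end{proposition}

\begin{proposition}[\cite{BP,Bay,BM,Cha}]\label{prop:std}
Let $\Omega\subset M$ be a domain with $m(\Omega)=v<1$.
\begin{enumerate}[(1)]
\item If $\Ric\ge0$, then $I_M$ is concave. Hence $h(M)=2I_M(1/2)$, and
Cheeger's inequalities give $\lambda(\Omega)\ge I_M(v)^2/4v^2$ and
$\lambda_1(M)\ge h(M)^2/4$.
\item If $I_M\ge P$ on $(0,v]$ for a positive continuous $P$, then
$\lambda(\Omega)\ge\inf\int_0^vP^2\varphi'^2\big/\int_0^v\varphi^2$,
the infimum being over Lipschitz $\varphi\ne0$ with $\varphi(v)=0$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Topping \cite{Top}]\label{prop:top}
Every smooth compact Riemannian disc satisfies
$|\partial D|^2\ge J_D(|D|)$.
\end{proposition}

Gromov compares each geodesic $\gamma_x$ with a meridian of the model.
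We cannot do so, because a single geodesic may meet no curvature at
all. Instead we construct from the model a function $\Psi$ such that the
integral of $\Psi(\kappa)$ can be bounded along every geodesic,
whichever values of $\kappa$ it meets and in whichever order. The
integral of $\Psi(\kappa)$ over $E$ depends only on the distribution of
$\kappa$. The proof uses a verification function, as in optimal control.

\begin{definition}
A \emph{needle} is a positive function $Y$ on an interval $(0,b]$, with
locally absolutely continuous derivative, such that
\[
 r_Y:=-YY''-\frac{Y'^2}{n-1}\ge0 .
\]
A \emph{sorted cap} is a needle $I$ with $I(0+)=0$ for which $r_I$ is
bounded and non-increasing.
\end{definition}

For a needle, $Y^{n/(n-1)}$ is positive and concave. Consequently
\begin{equation}\label{eq:needle}
 Y'(w)<Y(w)/w,\qquad Y(w)/w\to\infty\quad(w\to0).
\end{equation}
Let $I$ be a sorted cap on $(0,a]$. As in Lemma~\ref{lem:ode},
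$I^{n/(n-1)}$ has a finite positive derivative at $0$, so
$I\asymp v^{1-1/n}$ and $I'\asymp v^{-1/n}$ near $0$. We always continue
$I^{n/(n-1)}$ beyond $a$ along its tangent line, as long as it is
positive. This extends $I$ to an interval $(0,\bar a)$,
$\bar a\le\infty$, with $r_I=0$ beyond $a$. The function $p(v)=I(v)/v$
has negative derivative and maps $(0,\bar a)$ onto $(0,\infty)$. So for
any needle $Y$ we can define $\sigma(w)$ by
\begin{equation}\label{eq:match}
 p(\sigma(w))=Y(w)/w .
\end{equation}

\begin{lemma}[Calibration]\label{lem:cal}
Let $I$ be a sorted cap on $(0,a]$. There are functions $A$ and $C$ on
$(0,\bar a)$ with
\[
 A>0,\qquad A'>0,\qquad C'=I'A',\qquad C>AI',
\]
and a concave non-decreasing $\Psi\colon[0,\infty)\to\mathbb R$, such
that
\begin{equation}\label{eq:cal}
 \int_0^b\Psi(\kappa(w))\,dw\le
 Y(b)\big[C(\sigma(b))-A(\sigma(b))\,Y'(b)\big]
\end{equation}
for every needle $Y$ on $(0,b]$ and every measurable
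$0\le\kappa\le r_Y$. Equality holds for $Y=I$, $b=a$, $\kappa=r_I$.
Conversely, equality implies that $\kappa=r_Y$ almost everywhere and
$Y(w)=cI(w/c)$ with $c=b/\sigma(b)$.
\end{lemma}

\begin{proof}
Write $H=I'$ and $\beta=(n-2)/(n-1)$, so that
\begin{equation}\label{eq:H}
 -IH'=r_I+(1-\beta)H^2 .
\end{equation}
Since $v/I^2$ is integrable at $0$, the Volterra equation
\[
 \zeta(v)=v+\beta\int_0^v(v-w)\,\frac{r_I(w)}{I(w)^2}\,\zeta(w)\,dw
\]
has a positive convex solution with $\zeta(0)=0$ and $\zeta'(0)=1$. In
particular $\zeta'\ge\zeta/v$. Put
\[
 A=\zeta I^{-\beta},\quad Z=IA',\quad
 C=Z+2\beta HA=\zeta'I^{1-\beta}+\beta H\zeta I^{-\beta},\quad
 W=CH-\beta AH^2 .
\]
From $\zeta''=\beta r_II^{-2}\zeta$ and \eqref{eq:H} we obtain
\begin{align*}
 C'&=H\zeta'I^{-\beta}+\beta\zeta I^{-1-\beta}(r_I+IH'-\beta H^2)=HA',\\
 W'&=A'\big((1-\beta)H^2+IH'\big)=-r_IA' .
\end{align*}
The inequality $\zeta'\ge\zeta/v$ gives $Z\ge A(p-\beta H)$. As $p>0$,
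$p>H$ and $0\le\beta<1$, it follows that
\begin{equation}\label{eq:sign}
 \frac Z{p-H}>\beta A\ge0,\qquad C\ge A(p+\beta H)>AH .
\end{equation}
This proves the assertions on $A$ and $C$.

The function $W$ is bounded, since $A(0+)=0$ and $r_I$ vanishes beyond
$a$. Define
\[
 \Psi(z)=\inf_{0<v<\bar a}\big(A(v)z+W(v)\big),\qquad z\ge0 .
\]
It is finite, concave and non-decreasing. The expression in parentheses
has derivative $A'(v)(z-r_I(v))$ with respect to $v$. Because $r_I$ is
non-increasing,
\begin{equation}\label{eq:touch}
 \Psi(r_I(v))=A(v)\,r_I(v)+W(v).
\end{equation}

Now let $Y$ be a needle. We evaluate all functions that belong to the
cap at $\sigma(w)$ and put
\[
 e=H-Y',\qquad Q=Y\,(C-AY').
\]
Differentiation of \eqref{eq:match} gives $Y\sigma'=I\,(1+e/(p-H))$.
Hence
\begin{align*}
 Q'&=Ar_Y+CY'-\beta AY'^2+Ze\Big(1+\frac e{p-H}\Big)\\
   &=Ar_Y+W+\Big(\frac Z{p-H}-\beta A\Big)e^2\ \ge\ \Psi(\kappa).
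\end{align*}
For the second line we substituted $Y'=H-e$ and used
$C-2\beta AH=Z$. By \eqref{eq:needle}, $\sigma(w)\to0$ as $w\to0$. So
for small $w$ we have $H>0$, and $Q\ge YA(p+\beta H-Y')\ge0$ by
\eqref{eq:sign} and \eqref{eq:needle}. Integration yields
\eqref{eq:cal}.

For $Y=I$ we have $\sigma(w)=w$, $e=0$ and $Q(0+)=0$, so
\eqref{eq:touch} gives equality. In general, equality forces
$\kappa=r_Y$ and $e=0$. Then $\sigma'=I/Y=\sigma/w$, and $\sigma$ is
linear.
\end{proof}

\begin{lemma}[Sorting]\label{lem:sort}
Let $M\in\cM_k$, and let $E$ be an isoperimetric region with $m(E)=a$
and mean curvature $s$. Let $I$ be a sorted cap on $(0,a]$ such that
$r_I$ is a rearrangement of $\kappa|_E$. If $s\ge I'(a)$, then
$|\partial E|/|M|\ge I(a)$.
\end{lemma}

\begin{proof}
On $\gamma_x$ use the coordinate $w=\int_t^{c(x)}y_x\in(0,b_x]$ and put
$Y_x(w)=y_x(t)$. By Proposition~\ref{prop:gmt}, $Y_x$ is a needle with
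$Y_x(b_x)=1$, $Y_x'(b_x)=s$ and
$r_{Y_x}=\Ric(\gamma_x',\gamma_x')+|S_0|^2$. Let $\sigma_x$ be the value
of $\sigma$ at $b_x$. The function $C-AI'(a)$ has derivative
$A'\,(I'-I'(a))$ and $I$ is concave, so its maximum is attained at $a$.
Lemma~\ref{lem:cal} now gives
\begin{equation}\label{eq:sort}
\begin{split}
 I(a)\big[C(a)-A(a)I'(a)\big]=\int_E\Psi(\kappa)\,dm
 &\le\frac1{|M|}\int_\Sigma\big[C(\sigma_x)-A(\sigma_x)s\big]\,dx\\
 &\le\frac{|\partial E|}{|M|}\big[C(a)-A(a)I'(a)\big],
\end{split}
\end{equation}
and the last bracket is positive.
\end{proof}

The right side of \eqref{eq:cal} is affine in $Y'(b)$. This allows us to
move curvature from one side of a hypersurface to the other.

\begin{lemma}[Balancing]\label{lem:bal}
Every rearrangement $r$ of $k$ on $[0,1]$ satisfies
$I_r(1/2)\ge I_*(1/2)$. If $k>0$ on $(0,1)$, equality implies
$r=k^\sharp$ almost everywhere.
\end{lemma}

\begin{proof}
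Apply Lemma~\ref{lem:cal} with the cap $I_*|_{(0,1/2]}$. By symmetry
$I_*'(1/2)=0$, so $C$ has its maximum at $1/2$, and $C(1/2)>0$. The
needles $I_r(w)$ and $I_r(1-w)$ on $(0,1/2]$ have the same end value,
hence the same number $\sigma=\sigma(1/2)$, and they have opposite end
slopes. Adding the two inequalities \eqref{eq:cal} gives
\[
 2I_*(\tfrac12)C(\tfrac12)=\int_0^1\Psi(k)=\int_0^1\Psi(r)
 \le2I_r(\tfrac12)C(\sigma)\le2I_r(\tfrac12)C(\tfrac12).
\]
Suppose that $k>0$ and that equality holds. Then $C$ increases strictly
on $(0,1/2]$, so $\sigma\ge1/2$. Both needles are rescaled copies of the
extended cap on $(0,\sigma]$. The extension has zero curvature beyond
$1/2$, whereas $r>0$ almost everywhere. Thus $\sigma=1/2$ and
$I_r=I_*$.
\end{proof}

Two more lemmas are needed for surfaces.

\begin{lemma}\label{lem:union}
Suppose that $D^*$ exists. If $E\subset D$ is a finite union of disjoint
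smooth closed discs $D_i$, then $|\partial E|^2\ge J_D(|E|)$.
\end{lemma}

\begin{proof}
We have $J_{D_i}\ge J_D>0$ on $(0,|D_i|]$. So $D_i^*$ exists, and
$|\partial D_i|\ge|\partial D_i^*|$ by Proposition~\ref{prop:top}.
Remove a collar of width $t$ from each $D_i^*$, and let $x(t)$ and
$\ell(t)$ be the total area and boundary length of what remains. As
long as $x>0$ we have $x'=-\ell$ and, by Gauss-Bonnet,
$-\ell'\ge2\pi-\int_0^xK^*=J_D'(x)/2$. Thus $\ell^2-J_D(x)$ is
non-increasing. Its final value is $0$, so its initial value is
non-negative.
\end{proof}

\begin{lemma}[Spectral calibration]\label{lem:spec}
Let $n=2$, let $S_+$ be a hemisphere of $M_k^*$, and put
$\lambda^*=\lambda(S_+)$. There are a constant $A_0>0$ and a positive
function $\Phi$ on $[0,\infty)$, with $A_0z-\Phi(z)$ non-decreasing,
such that
\[
 \int_B\Phi(K)\ge2\pi A_0
\]
for every rotationally symmetric disc $B$ without cone point, with
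bounded curvature $K\ge0$ and with $\lambda(B)=\lambda^*$. Equality holds
if and only if $B$ is isometric to $S_+$.
\end{lemma}

\begin{proof}
Let $t\in[0,T]$ be the distance from the pole of $S_+$, let $L(t)$ be
the length of the parallel, and put $H=L'/L$. The curvature
$K_*=-H'-H^2$ is non-negative and non-increasing. Let $u>0$ be the first
eigenfunction and $q=-u'/u$. Then
\[
 q'=\lambda^*+q^2-Hq,\qquad q(0)=0,\qquad q'(0)=\lambda^*/2,\qquad
 q(T-)=\infty .
\]
Since $q>0$ and $H'\le0$, we have $q''\ge(2q-H)q'$, and therefore
$q'>0$. Define
\begin{gather*}
 A(t)=2\int_t^TL(y)\int_y^T\frac{u'(z)^2}{L(z)}\,dz\,dy,\qquad A_0=A(0),\\
 C=uu'-A',\qquad W=HA'+\lambda^*u^2+u'^2 .
\end{gather*}
These functions are bounded, $A'<0$ on $(0,T)$, and $A(T)=C(T)=0$. Using
$A''=HA'+2u'^2$ and $u''+Hu'+\lambda^*u=0$ we find
\begin{equation}\label{eq:ids}
\begin{gathered}
 HA'+C'=-q'u^2,\qquad C+A'=-qu^2,\\
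 CH-q'u^2=-W,\qquad W'=-K_*A' .
\end{gathered}
\end{equation}
Put $\Phi(z)=\sup_{0<t\le T}(A(t)z+W(t))$. Then
$\Phi\ge W(T)=u'(T)^2>0$, and $A_0z-\Phi(z)$ is non-decreasing because
$A\le A_0$. The last identity in \eqref{eq:ids} and the monotonicity of
$K_*$ give $\Phi(K_*)=AK_*+W$.

Let $\tilde L,\tilde H,\tilde q$ be the corresponding functions of $B$,
defined on $(0,\tilde T)$. The function $\tilde q$ is positive, with
limits $0$ and $\infty$ at the two ends. Define $\tau(t)$ by
$q(\tau)=\tilde q(t)$ and evaluate all functions that belong to $S_+$ at
$\tau$. With $e=H-\tilde H$, the equations for $q$ and $\tilde q$ give
$\tau'=1+qe/q'$. For $Q=\tilde L\,(A\tilde H+C)$ we get from
\eqref{eq:ids}
\begin{align*}
 Q'/\tilde L&=-AK+C(H-e)-\Big(1+\frac{qe}{q'}\Big)(q'u^2+A'e)\\
 &=-AK-W-\frac{A'q}{q'}\,e^2\ \ge\ -\Phi(K).
\end{align*}
As $Q(0+)=2\pi A_0$ and $Q(\tilde T-)=0$, the inequality follows. It is
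an equality for $B=S_+$. Conversely, equality gives $e=0$, hence
$\tau(t)=t$ and $\tilde L=L$.
\end{proof}

We can now assemble the proofs.

\begin{proof}[Proof of Theorem~\ref{thm:LG}]
Let $E\subset M\in\cM_k$ be an isoperimetric region with $m(E)=v$ and
mean curvature $s$. Let $r$ be the decreasing rearrangement of
$\kappa|_E$ on $[0,v]$, followed by the increasing rearrangement of
$\kappa|_{M\setminus E}$ on $[v,1]$. This is a $v$-sorted rearrangement
of $k$. If $s\ge I_r'(v)$, apply Lemma~\ref{lem:sort} to $E$ and the cap
$I_r|_{(0,v]}$. Otherwise apply it to the complementary region, whose
mean curvature is $-s$, and to the cap $I_r(1-w)$ on $(0,1-v]$. In both
cases
\begin{equation}\label{eq:main}
 I_M(v)\ge I_r(v)\ge\cI_k(v).
\end{equation}
Lemma~\ref{lem:real} shows that the bound cannot be improved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cheeger}]
Proposition~\ref{prop:std}, \eqref{eq:main} and Lemma~\ref{lem:bal} give
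\[
 h(M)=2I_M(1/2)\ge2I_r(1/2)\ge2I_*(1/2).
\]
Lemma~\ref{lem:real} with $r=k^\sharp$ shows that this is the infimum.
If $M=M_k^*$, the equator gives equality.

Now let $k>0$ and suppose that $M$ attains the infimum. By
Lemma~\ref{lem:bal}, $r=k^\sharp$. We may assume $s\ge0$. Then equality
holds in \eqref{eq:sort}, and since $A>0$ we get $s=0$. So equality holds
in \eqref{eq:sort} on both sides of $\Sigma$. As in Lemma~\ref{lem:bal},
$\sigma_x=1/2$ for almost every $x$. By Lemma~\ref{lem:cal}, for almost
every $x$ the needle $Y_x$ is a rescaled copy of $I_*|_{(0,1/2]}$ and
$S_0=0$ along $\gamma_x$.

Let $f$ be the warping function of $M_k^*$ and $T$ the distance from its
pole to its equator. We have shown that
$\dist(\gamma_x(T),\partial E)=T$, and that the Jacobi fields obtained
by varying $x$ are $f(T-t)/f(T)$ times parallel fields. By continuity
this holds for all $x\in\Sigma$. In particular $x\mapsto\gamma_x(T)$ is
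locally constant.

Fix $x_0\in\Sigma$, let $o=\gamma_{x_0}(T)$, and let $U$ be the set of
unit vectors $\xi$ at $o$ with $\exp_o(T\xi)\in\partial E$. This set is
closed and not empty. For $\xi\in U$ the point $\exp_o(T\xi)$ is nearest
to $o$, so it lies in $\Sigma$. Near this point $\gamma_x(T)=o$, and
$x\mapsto-\gamma_x'(T)$ is a local diffeomorphism because $f_t(0)=1$.
Hence $U$ is also open, and it is the whole unit sphere. The radial
geodesics are minimizing up to time $T$, and their endpoints are
distinct since each has only one inward normal. So the closed ball of
radius $T$ about $o$ is isometric to a hemisphere of $M_k^*$, and its
boundary is the component of $\Sigma$ through $x_0$. The same holds on
the other side of this component. The two balls form an open and closed
subset of $M$, and thus $M$ is isometric to $M_k^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FK}]
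The first inequality follows from Theorem~\ref{thm:LG} and
Proposition~\ref{prop:std}(1). By Lemma~\ref{lem:real},
\begin{equation}\label{eq:test}
 F_k(v)\le\int_0^vI_r^2\varphi'^2\Big/\int_0^v\varphi^2
\end{equation}
for every piecewise monotone rearrangement $r$ of $k$ and every
Lipschitz $\varphi\ne0$ with $\varphi(v)=0$. If $w\le v\le1/2$, then
concavity gives $I_r(w)\le I_r(v)\frac{1-w}{1-v}\le I_r(v)(2-w/v)$. For
$\varphi=v-w$ the right side of \eqref{eq:test} is therefore at most
$7I_r(v)^2/v^2$. This proves the second inequality.

A $w$-sorted rearrangement $r$ of $k$ satisfies
$k_\uparrow(x-w)\le r(x)\le k_\uparrow(x)$ for almost all $x>w$. So these
functions tend to $k_\uparrow$ in $L^1$, uniformly as $w\to0$. By
Lemma~\ref{lem:ode}, $\cI_k(w)=(\gamma_k+o(1))w^{1-1/n}$. For
$P(w)=\gamma w^{1-1/n}$, the substitution $t=nw^{1/n}/\gamma$ turns the
quotient in Proposition~\ref{prop:std}(2) into the radial Rayleigh
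quotient of a Euclidean ball of radius $nv^{1/n}/\gamma$. Its infimum is
$(j_{n/2-1}\gamma/n)^2v^{-2/n}$, which gives the lower bound for the
limit. The upper bound follows from \eqref{eq:test} with
$r=k_\uparrow$, because the concavity of $J_{k_\uparrow}$ gives
\begin{equation}\label{eq:cone}
 I_{k_\uparrow}(w)\le\gamma_kw^{1-1/n}\qquad(0\le w\le1).
\end{equation}
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
Let $u>0$ be the first eigenfunction of $D$ and $u^*$ its decreasing
rearrangement. Put $x(t)=|\{u>t\}|$ and $U(x)=\int_0^xu^*$. Since $u$ is
strictly superharmonic, its level sets have zero area, and for a regular
value $t$ the components of $\{u\ge t\}$ are discs. Lemma~\ref{lem:union}
and the coarea formula give, for almost every $t$,
\begin{equation}\label{eq:tal}
 J_D(x)\le|\{u=t\}|^2
 \le\int_{u=t}|\nabla u|\int_{u=t}\frac1{|\nabla u|}
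 \le-x'(t)\,\lambda(D)\,U(x).
\end{equation}
Divide by $J_D(x)$ and integrate in $t$. This gives
$u^*\le\lambda(D)Gu^*$, where $G$ is the integral operator with the
symmetric kernel $\int_{\max\{x,y\}}^{|D|}dz/J_D(z)$. The first
eigenfunction $\varphi>0$ of $D^*$ depends on $x$ only and satisfies
$\varphi=\lambda(D^*)G\varphi$. Taking the inner product with $\varphi$
we obtain $\lambda(D)\ge\lambda(D^*)$.

In the case of equality, \eqref{eq:tal} consists of equalities for
almost every $t$. By continuity,
$|\nabla u|=\lambda(D)U(x(u))/\sqrt{J_D(x(u))}>0$ wherever $u<\max u$.
This set is thus a collar of $\partial D$ on which $|\nabla u|$ and
$\Delta u$ are functions of $u$. Its level curves are then parallel and
of constant geodesic curvature, and their lengths are $\sqrt{J_D(x)}$.
So the collar is isometric to $D^*$ without its pole. It is dense in
$D$, and the claim follows.
\end{proof}

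\begin{proof}[Proof of Theorem~\ref{thm:gap}]
(i) Odd reflection in the equator shows $\lambda_1(M_k^*)\le\lambda^*$.
So it suffices to prove that every $M\in\cM_k$ with
$\lambda_1(M)\le\lambda^*$ is isometric to $M_k^*$. By Gauss-Bonnet, $M$
is a sphere or a projective plane.

Let $M$ be a sphere. By Cheng \cite{Che} the nodal set of a first
eigenfunction is a smooth simple closed curve. Let $D$ be one of the two
discs it bounds, so that $\lambda(D)=\lambda_1(M)\le\lambda^*$. The
function $\lambda(D^*(a))$ is continuous, strictly decreasing, and
unbounded as $a\to0$. If $J_D$ has a first zero $a_0\in(0,|D|]$, this
function tends to $0$ as $a\to a_0$, because $\int^{a_0}dx/J_D$
diverges. Otherwise its value at $|D|$ is at most $\lambda^*$ by
Theorem~\ref{thm:disc}. In both cases there is an $a\le|D|$ such that
$B=D^*(a)$ has $\lambda(B)=\lambda^*$. As $\Phi>0$, Lemma~\ref{lem:spec}
gives
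\begin{equation}\label{eq:nodal}
 \int_D\Phi(K)\ge\int_B\Phi(K)\ge2\pi A_0 .
\end{equation}
Put $\Theta(z)=A_0z-\Phi(z)$. We add \eqref{eq:nodal} for the two discs
and use $\int_MK=4\pi$, $\int_{S_+}K_*=2\pi$ and the monotonicity of
$\Theta$:
\[
 0\ge\int_M\Theta(K)\,dm\ge\int_0^1\Theta(k)
 =\frac1{|S_+|}\int_{S_+}\Theta(K_*)=0 .
\]
Hence equality holds in \eqref{eq:nodal}, that is, $D^*=B=S_+$. Then
$\lambda(D)\le\lambda(D^*)$, and Theorem~\ref{thm:disc} shows that $D$ is
isometric to $S_+$. This applies to both discs, so $M$ is isometric to
$M_k^*$.

If $M$ were a projective plane, its double cover would lie in $\cM_k$.
By the above, the cover has no positive eigenvalue below $\lambda^*$, so
a first eigenfunction of $M$ would lift to a first eigenfunction. The
deck transformation would map each of the two closed nodal discs to
itself and would have a fixed point. This is impossible.

(ii) Let $k=k_\theta$ be equal to $n-1$ on $[0,\theta]$ and to $0$
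elsewhere, and put
$h_n=h(S^n)=\big(\int_0^{\pi/2}\cos^{n-1}t\,dt\big)^{-1}$. The sorted
sphere consists of two unit hemispheres joined by a cylinder of length
$\ell=2(1-\theta)/(\theta h_n)$. It is a $C^1$ limit of smooth convex
hypersurfaces. So the bound $\lambda_1\ge\pi^2/\mathrm{diam}^2$ for
$\Ric\ge0$ \cite{ZY} gives
\[
 \lambda_1(M_k^*)\ge\frac{\pi^2}{(\ell+\pi)^2}
 =(1+o(1))\,\frac{\pi^2}4\,\theta^2h_n^2\qquad(\theta\to0).
\]
Now put all the curvature at one end, that is, take $r=k_\uparrow$. Then
$I_r(v)=\gamma_kv^{1-1/n}$ on $[0,1-\theta]$. On $[1-\theta,1]$ we have
$f_{tt}=-f$, so this part has the same ratio of boundary area to volume
as a cap of the unit sphere. That cap is larger than a hemisphere
because $I_r'(1-\theta)>0$. Hence $I_r(1-\theta)\le\theta h_n$ and
$\gamma_k\le\theta h_n/(1-\theta)$.

On the spheres of Lemma~\ref{lem:real} use the first non-constant radial
Neumann eigenfunction of the Euclidean ball of radius $n/\gamma_k$,
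written in the coordinate $v$ and approximated by Lipschitz functions
of mean zero. By \eqref{eq:cone},
\begin{equation}\label{eq:counter}
 \inf_{M\in\cM_{k_\theta}}\lambda_1(M)\le
 \Big(\frac{j_{n/2}}n\Big)^2\frac{\theta^2h_n^2}{(1-\theta)^2}.
\end{equation}
It remains to check that $j_{n/2}<n\pi/2$. The number $j_{3/2}$ is the
root of $\tan x=x$ in $(\pi,3\pi/2)$. For $n\ge4$ use
$j_\nu^2<2(\nu+1)(\nu+3)$ \cite[\S15.3]{Wat}.
\end{proof}

\section{Further Results}

Curvature sequences with two values lead to explicit inequalities. The
harmonic mean bound of \cite{Vey} is void when $\rho$ vanishes on a set
of positive volume. The following bounds are not.

\begin{thm}
Let $\Ric\ge0$ on $M$. Then for every $t>0$
\[
 h(M)\ge m\{\rho\ge t\}\,\sqrt{\frac t{n-1}}\;h(S^n),\qquad
 \lambda_1(M)\ge\frac t{2\pi}\,\big(m\{\rho\ge t\}\big)^2 .
\]
The constant in the first inequality is best possible in each dimension,
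and $1/2\pi$ is the best constant that is independent of the dimension.
\end{thm}

\begin{proof}
Scale so that $t=n-1$, and let $\theta=m\{\rho\ge t\}>0$. Then
$M\in\cM_{k_\theta}$ and $2I_*(1/2)=\theta h_n$, so
Theorem~\ref{thm:cheeger} gives the first inequality and its sharpness.
From $\cos x\le e^{-x^2/2}$ on $[0,\pi/2]$ we get $h_n^2\ge2(n-1)/\pi$,
and Cheeger's inequality gives the second one. Its sharpness follows
from \eqref{eq:counter} on letting $\theta\to0$ and $n\to\infty$, since
$h_n^2/(n-1)\to2/\pi$ and $j_{n/2}/n\to1/2$.
\end{proof}

For surfaces the whole profile is explicit. The inequalities of
L\'evy-Gromov and B\'erard-Meyer remain true when the minimum of $K$ is
replaced by the expected minimum of two random samples.

\begin{thm}
Let $n=2$ and $\bar k=\int_0^1\!\int_0^1\min\{k(x),k(y)\}\,dx\,dy$. Then
$\cI_k(v)^2=\bar k\,v(1-v)$. Consequently, if
$\Omega\subset M\in\cM_k$, then $\lambda(\Omega)$ is at least the first
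Dirichlet eigenvalue of the cap of relative area $m(\Omega)$ in the
round sphere of curvature $\bar k$.
\end{thm}

\begin{proof}
Equation \eqref{eq:ode} reads $-(I^2)''=2r$. Hence
\[
 I_r(v)^2=2v(1-v)\int_0^1\chi r,\qquad
 \chi(w)=\min\Big\{\frac wv,\frac{1-w}{1-v}\Big\}.
\]
The function $\chi$ is uniformly distributed on $[0,1]$. By the
Hardy-Littlewood inequality $\int\chi r\ge\int_0^1xk(x)\,dx=\bar k/2$,
with equality for the $v$-sorted function $r=k\circ\chi$. Finally,
$\sqrt{\bar k\,v(1-v)}$ is the profile of the round sphere of curvature
$\bar k$, and Proposition~\ref{prop:std}(2) applies.
\end{proof}

Two questions remain open for $n\ge3$. We do not know the exact values
of $F_k(v)$ and of $\inf_{\cM_k}\lambda_1$ for general $k$; by
Theorem~\ref{thm:gap}(ii) the latter involves arrangements other than
$k^\sharp$. Nor do we know the sharp form of Theorem~\ref{thm:LG} when
$k$ takes negative values.

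\end{document}
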